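\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,array,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\im}{\operatorname{Im}}

\title{Lyapunov stability of polynomial Hamiltonians\\ with two degrees of freedom is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

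\begin{document}
\maketitle

\begin{abstract}
We prove that Lyapunov stability of an equilibrium is undecidable for polynomial
Hamiltonians on $\R^4$ with rational coefficients and a fixed bound on the degree.
Arnold's stability problem is therefore undecidable in dimension four, and it is so
for conservative systems. The number of degrees of freedom is optimal. The equilibria
we construct are isolated, and their stability is determined by a Taylor polynomial of
fixed order. With three degrees of freedom the problem is undecidable even for
nondegenerate, linearly stable equilibria. In the proof, KAM tori enclose the
equilibrium at arbitrarily small scales precisely when a given Diophantine equation
has a solution.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the following property of Hamilton's equations
$\dot q=\partial_pH$, $\dot p=-\partial_qH$.

\begin{definition}[Stability]
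Let $H(x)$, $x=(q,p)$, be real analytic near the origin, with $H(0)=0$ and $dH(0)=0$.
We call $H$ \emph{stable} if the origin is Lyapunov stable: each of its neighbourhoods
contains the whole forward orbit of every point close enough to the origin. We call $H$
\emph{$D$-determined} if the Hamiltonians $H+R$, with $R$ real analytic and
$R=O(|x|^{D+1})$, are either all stable or all unstable.
\end{definition}

Arnold asked in 1976 whether an algorithm can decide the stability of an equilibrium of
a polynomial vector field with rational coefficients~\cite{Arn76}. Da Costa and Doria
gave a negative answer for fields written with elementary transcendental
functions~\cite{dCD}. The polynomial problem was recently shown to be undecidable by
Korda~\cite{Kor}, who reports undecidability in dimension five and lists dimensions
three and four as open. Shevchenko, Liu and Liu~\cite{SLL} then proved that Lyapunov
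stability and asymptotic stability are undecidable for homogeneous cubic fields in
large dimension.

These results do not cover Hamiltonian systems, the setting in which the stability
problem arose. The simulation in~\cite{Kor} corrects its errors by contracting phase
space, whereas a Hamiltonian flow preserves volume. Two degrees of freedom are moreover
the case in which the classical theory is most successful. Invariant tori separate the
energy levels, and by the work of Arnold and Moser a few Taylor coefficients settle
the stability of a generic equilibrium~\cite{Arn61,SM}. We show that no algorithm
completes this theory.

\begin{mainthm}
For some integer $D$, it is undecidable whether a given Hamiltonian
$H\in\Q[q_1,p_1,q_2,p_2]$ of degree at most $D$, with $H(0)=0$ and $dH(0)=0$, is stable.
The problem stays undecidable under the promise that $H$ is $D$-determined and that the
origin is an isolated equilibrium.
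\end{mainthm}

Three remarks place the statement in context.

\begin{remark}[Dimension]
The Main Theorem settles Arnold's problem in dimension four. Unlike those
of~\cite{Kor,SLL}, our fields are not homogeneous. The degree $D$ is large, and we have
not tried to reduce it. We prove nothing about general vector fields in dimension two
or three.
\end{remark}

\begin{remark}[Optimality]
With one degree of freedom stability is decidable (Proposition~\ref{prop:one}). Adding
uncoupled harmonic oscillators does not affect stability. So the Hamiltonian form of
Arnold's problem is undecidable exactly when there are at least two degrees of freedom.
\end{remark}

\begin{remark}[Elliptic equilibria]
Our Hamiltonians on $\R^4$ have no quadratic part. One more degree of freedom gives
undecidability with a fixed nondegenerate quadratic part whose flow is periodic
(Theorem~\ref{thm:elliptic}). These equilibria are resonant. For instability of
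nonresonant elliptic equilibria, a different question, see~\cite{FPSS}.
\end{remark}

\subsection*{Proof outline}

We start from a family of Diophantine equations, indexed by $n\in\N$, whose solvability
is undecidable. From $n$ we compute a polynomial $H_n$ such that
\begin{equation}\label{eq:reduction}
  \text{the $n$-th equation has an integer solution}\iff H_n\text{ is stable}.
\end{equation}

\paragraph{A standard map appears at every scale.}
Near the origin, the level $\{H_n=0\}$ is a topological cone over a torus. In suitable
coordinates $(\vartheta,r)$, in which the origin is at $r=\infty$, the motion on it is
described by a small perturbation of Chirikov's standard map~\cite{Chi},
\[
  r'=r\pm K\cos\vartheta,\qquad \vartheta'=\vartheta+r'.
\]
The parameter $K$ varies very slowly with $r$. Near a zero of $K$ there are invariant
curves, which block the way out. If $K$ is large at all small scales, some orbits travel
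through all of them.

\paragraph{The parameter searches for a solution.}
In each passage a fast oscillator receives finitely many weak kicks. They add up with
the phases at which they arrive, so $K$ is an exponential sum in a variable $y$ that
measures the scale. We can prescribe polynomial amplitudes and polynomial phases. This
is enough to read a tuple of integers off the fractional parts of $y,y^2,y^3,\dots$ and
to test whether it solves the equation.

\subsection*{Roadmap}

We begin with the last link of the reduction. Section~\ref{sec:return} shows how the
parameter $K$ decides stability. Section~\ref{sec:arith} builds the exponential sum,
and contains all the arithmetic. Section~\ref{sec:ham} writes down $H_n$, and
Section~\ref{sec:passage} computes its return map. The pieces are put together in
Section~\ref{sec:proof}. Section~\ref{sec:other} treats one and three degrees of
freedom. Table~\ref{tab} shows where each difficulty is dealt with.

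\begin{table}[t]
\centering\small
\begin{tabular}{@{}>{\raggedright\arraybackslash}p{0.38\textwidth}
>{\raggedright\arraybackslash}p{0.39\textwidth}l@{}}
\toprule
Difficulty & Remedy & Where\\
\midrule
only the zero energy level is under control & KAM tori persist on nearby levels
 & Lemma~\ref{lem:barrier}\\
one real number must carry several integers & powers close to integers
 & Lemma~\ref{lem:code}\\
the oscillator keeps turning between kicks & a penalty for the extra phase
 & Proposition~\ref{prop:K}\\
the phases contain $\pi$, the data are rational & Lorentzian pulses of mass $\pi$
 & \eqref{eq:pulses}\\
clearing denominators creates equilibria & a positive term of high order
 & Lemma~\ref{lem:horn}\\
\bottomrule
\end{tabular}
\caption{The difficulties in the construction.}\label{tab}
\end{table}

\subsection*{Conventions}

On $\R^4$ we use the polar coordinates
\[
  z=p_1+\ii q_1=\sqrt v\,\e^{\ii\theta},\qquad q_2+\ii p_2=\sqrt u\,\e^{\ii t}.
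\]
Thus $|x|^2=u+v$, and $t$ is an angle. A dot denotes the derivative in physical time,
and a variable used as a subscript denotes a partial derivative. Hamilton's equations give
\begin{equation}\label{eq:polar}
  \dot\theta=2H_v,\qquad \dot v=-2H_\theta,\qquad \dot t=-2H_u .
\end{equation}
Constants in $O(\cdot)$ may depend on the input $n$ and on the Hamiltonian, but never on
the scale.

\section{Stability read off from a return map}\label{sec:return}

Fix an integer $L\ge2$ and put
\begin{equation}\label{eq:coords}
  \nu(v)=\tfrac1L\,v^{1/L-1},\qquad r=\pi\nu(v),\qquad \vartheta=\theta+\tfrac r2 .
\end{equation}
To a large number $y_0$ we associate $v_0=y_0^{-L}$, $\nu_0=\nu(v_0)$ and $r_0=\pi\nu_0$.

If a piece of $\{H=0\}$ is a graph $u=U(t,\theta,v)$ on which $H_u<0$, then
by~\eqref{eq:polar} the angle $t$ increases along its orbits, and
\begin{equation}\label{eq:reduced}
  \frac{d\theta}{dt}=U_v,\qquad \frac{dv}{dt}=-U_\theta .
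\end{equation}
The \emph{$j$-th passage} is the map $(\vartheta,r)\mapsto(\vartheta',r')$ obtained by
solving~\eqref{eq:reduced} from $t=(j-\frac12)\pi$ to $t=(j+\frac12)\pi$, with angles
lifted to $\R$. For $U=v^{1/L}$ it is $(\vartheta,r)\mapsto(\vartheta+r,r)$.

\begin{definition}\label{def:std}
Let $K$ be a real $C^1$ function on a half-line, with $dK(y_0)/dr_0\to0$ as
$y_0\to\infty$. We say that $H$ has a \emph{standard return map with parameter $K$} if
the following hold, with errors uniform as $y_0\to\infty$.
\begin{itemize}
\item[(R1)] Near the origin, $\{H=0\}$ consists of the origin and a graph
$u=U(t,\theta,v)$, defined for all angles and all small $v>0$, on which $v/2<u^L<2v$
and $H_u<0$.
\item[(R2)] For $r=r_0$ and real $\vartheta$, the $j$-th passage is defined and
\[
  r'=r+(-1)^jK(y_0)\cos\vartheta+o(1),\qquad \vartheta'=\vartheta+r'+o(1).
\]
\item[(R3)] If $K(y_0)=0$, the solutions defining a passage extend holomorphically to
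the complex initial data $|r-r_0|\le3$, $|\im\vartheta|\le3$, and the formulas in (R2)
hold for these data. Along these solutions $H$ is holomorphic, $H_u\ne0$,
$v=v_0(1+o(1))$ and $u=y_0^{-1}(1+o(1))$.
\end{itemize}
\end{definition}

\subsection*{Large kicks}

The next argument is of the kind used for the standard map near its anti-integrable
limit~\cite{AA}.

\begin{proposition}\label{prop:unstable}
If $H$ has a standard return map whose parameter tends to $+\infty$, then $H$ is
unstable. More precisely, there are orbits in $\{H=0\}$ that start arbitrarily close to
the origin and reach a fixed distance from it.
\end{proposition}

\begin{proof}
Regard $K$ as a function of $r$. Choose $r_*$ such that for $r\ge r_*$ the errors in
(R2) are at most $1$, $K\ge100$ and $|dK/dr|\le\frac15$. Call a path in $\{r\ge r_*\}$
\emph{$j$-admissible} if $r$ oscillates by at most $5$ on it, and $\vartheta$ runs from
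one end to the other of an interval $\alpha+[0,\frac\pi3]$, with
$\alpha\in(j+1)\pi+2\pi\Z$, without leaving that interval.

Apply the $j$-th passage to such a path. The factor $(-1)^j\cos\vartheta$ lies in
$[-1,-\frac12]$, so $r'\le r-49$ everywhere. It equals $-1$ at one end and $-\frac12$ at
the other, so the values of $r'$ at the ends differ by at least $50-\frac12-5-2>42$.
Those of $\vartheta'$ differ by at least $42-\frac\pi3-2>3\pi$. Hence on some subpath
$\vartheta'$ runs exactly through an interval of the kind required for $j+1$. On this
subpath $|r'-(\vartheta'-\vartheta)|\le1$, so $r'$ oscillates by at most
$\frac{2\pi}3+2<5$. Its image is therefore $(j+1)$-admissible, unless it contains a point
with $r<r_*$.

Start with a $0$-admissible segment on which $r$ is constant and as large as we like.
The maximum of $r$ drops by at least $49$ at each step. So an orbit from this segment
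reaches $\{r<r_*\}$, where $v$ exceeds a fixed positive number. By (R1), the initial
segment tends to the origin as its value of $r$ tends to infinity.
\end{proof}

\subsection*{Vanishing kicks}

We need the invariant curve theorem in the following form.

\begin{fact}[{Moser; see \cite[\S\S32--33]{SM}}]\label{fact:moser}
There is $\epsilon_0>0$ with the following property. Let
\[
  \Phi(\vartheta,\xi)=(\vartheta+\xi+f_1,\ \xi+f_2),
\]
where $f_1,f_2$ are holomorphic for $|\im\vartheta|<1$, $|\xi|<2$, are $2\pi$-periodic in
$\vartheta$ and real for real arguments, and satisfy $|f_1|+|f_2|<\epsilon_0$. Suppose
that every closed curve $\xi=\xi(\vartheta)$ in the real annulus $|\xi|<2$ meets its image.
Then this annulus contains a $\Phi$-invariant simple closed curve that winds once around it.
\end{fact}

As in~\cite{Arn61,SM}, invariant curves will confine orbits. For use in
Section~\ref{sec:other} we allow slightly more than a change of energy. Fix an integer
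$h\ge0$, and for $\lambda\in\R^2$ put
\[
  H^\lambda=H-\lambda_1\,(\lambda_2+u+v)^{-h}.
\]
Given $y_0$, consider the box $\mathcal B=\{v\le2v_0,\ u^L\le8v_0\}$, a compact
neighbourhood of the origin. Its \emph{lid} is $\mathcal B\cap\{u^L=8v_0\}$ and its
\emph{shell} is $\mathcal B\cap\{v\ge v_0/2\}$. A path \emph{crosses the shell} if a
subpath lies in the shell and joins $\{v=v_0/2\}$ to $\{v=2v_0\}$. A path that starts in
$\mathcal B\cap\{v<v_0/2\}$ and leaves $\mathcal B$ must meet the lid or cross the shell.

\begin{lemma}[Barrier]\label{lem:barrier}
Let $H$ have a standard return map with parameter $K$, and let $y_0$ be a sufficiently
large zero of $K$. For all sufficiently small $\lambda$, the function $H^\lambda$ has no
zero on the lid, and no orbit of $H^\lambda$ in $\{H^\lambda=0\}$ crosses the shell.
\end{lemma}

\begin{proof}
By (R1), $H$ has no zero on the lid, and its zero set in the shell is the graph of $U$.
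For small $\lambda$, compactness and the implicit function theorem give the same
statements for $H^\lambda$, with a function $U^\lambda$ in place of $U$. The orbits on this
graph solve~\eqref{eq:reduced} for $U^\lambda$. Let $\Phi^\lambda$ be the map from
$t=-\frac\pi2$ to $t=\frac{3\pi}2$.

Choose $r_1\in\pi\Z$ with $|r_1-r_0|\le\frac\pi2$, and put $\xi=2(r-r_1)$. Applying (R3)
twice gives
\[
  \Phi^0(\vartheta,\xi)=(\vartheta+\xi+2r_1+o(1),\ \xi+o(1)),
  \qquad |\im\vartheta|\le1,\quad |\xi|\le2 ,
\]
and $2r_1\in2\pi\Z$. Take $y_0$ so large that the sum of the errors is below
$\epsilon_0/2$, and keep it fixed. Modulo $2\pi$, the complex solutions involved fill a
compact set on which $H_u\neq0$ and $u+v\ne0$. By continuous dependence on parameters,
$\Phi^\lambda$ is holomorphic on the same domain for small $\lambda$, with errors below
$\epsilon_0$. Also, its real solutions stay in $v_0/2<v<2v_0$.

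Since~\eqref{eq:reduced} is Hamiltonian, $\Phi^\lambda$ preserves $\oint v\,d\theta$ along
closed curves. A closed graph disjoint from its image would bound with it an annulus
of nonzero area, which is impossible. So Fact~\ref{fact:moser} provides an invariant
curve. Transporting it by the flow gives a $2\pi$-periodic family of simple closed curves
$\Gamma_t$ in the $(\theta,v)$-cylinder, each separating $v=v_0/2$ from $v=2v_0$. A solution
crossing the shell would lie on $\Gamma_t$ for some $t$. By uniqueness it would do so for
all $t$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:stable}
If $H$ has a standard return map whose parameter has arbitrarily large zeros, then $H$ is
stable.
\end{proposition}

\begin{proof}
Given a neighbourhood of the origin, choose a zero $y_0$ so large that $\mathcal B$ lies in
it and Lemma~\ref{lem:barrier} applies with $h=0$. An orbit starting near the origin has
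small energy $\lambda_1$ and lies in $\{H^\lambda=0\}$. It neither meets the lid nor crosses
the shell, so it stays in $\mathcal B$ forever.
\end{proof}

\section{The arithmetic skeleton: integers stored in a real number}\label{sec:arith}

Our only input from logic is the negative solution of Hilbert's tenth problem.

\begin{fact}[Davis, Putnam, Robinson, Matiyasevich; see \cite{Mat}]\label{fact:dprm}
There is $P\in\Z[n,s_2,\dots,s_k]$ such that the set of $n\in\N$ for which
$P(n,s_2,\dots,s_k)=0$ has a solution in integers is not decidable.
\end{fact}

We call these $n$ \emph{solvable}. Let $g\ge1$ be the degree of $P$ in $s_2,\dots,s_k$, and
let
\[
  P_n(s_1,\dots,s_k)=s_1^g\,P(n,s_2/s_1,\dots,s_k/s_1).
\]

The idea of turning a Diophantine equation into a sign question for a function of one
real variable is due to Richardson~\cite{Ric}; see also~\cite{Lac}. The functions used
there contain sines of sines, which a sum of weak kicks does not produce. We use instead
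the mechanism by which the powers of a Pisot number approach integers~\cite{Sal}.

\subsection*{The encoding}

Define the necklace polynomials $M_j\in\Q[y]$ by $y^j=\sum_{i\mid j}iM_i(y)$. Taking
logarithms verifies the cyclotomic identity~\cite{MR}
\begin{equation}\label{eq:cyclo}
  1-yT=\prod_{j\ge1}(1-T^j)^{M_j(y)}\qquad\text{in }\R[[T]].
\end{equation}
Put
\[
  W(y)=y^2\sum_{j=1}^{k+1}\sin^2\bigl(\pi M_j(y)\bigr),\qquad
  S_j(y)=\frac yj\sin(2\pi y^j),\qquad S=(S_1,\dots,S_k).
\]
The function $W$ tests whether $y$ encodes a tuple, and $S$ reads the tuple.

\begin{lemma}\label{lem:code}
\begin{itemize}
\item[(a)] Let $0<\epsilon<\frac12$. If $y$ is large and $W(y)\le y^{2\epsilon}$, there is
$s\in\Z^k$ with $s=O(y^\epsilon)$ and $S(y)=2\pi s+O(y^{2\epsilon-1})$.
\item[(b)] For every $s\in\Z^k$ there is a sequence $y\to\infty$ along which $W(y)$ is
bounded and $S(y)\to2\pi s$.
\end{itemize}
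\end{lemma}

\begin{proof}
Given integers $l_1,\dots,l_{k+1}$, put $e_j=M_j(y)-l_j$ and $f_j=\frac1j\sum_{i\mid j}ie_i$.
Then $y^j-jf_j\in\Z$, so $S_j=\frac yj\sin(2\pi jf_j)$. By~\eqref{eq:cyclo},
\begin{equation}\label{eq:series}
  \prod_{j\le k+1}(1-T^j)^{l_j}\equiv(1-yT)\exp\Bigl(\sum_{j\le k+1}f_jT^j\Bigr)
  \pmod{T^{k+2}} .
\end{equation}

(a) Let $l_j$ be the integer nearest to $M_j(y)$. Then $e_j$ and $f_j$ are
$O(y^{\epsilon-1})$. For $1\le j\le k$, the coefficient of $T^{j+1}$ on the right
of~\eqref{eq:series} is $-yf_j+O(y^{2\epsilon-1})$. On the left it is an integer, which we
call $-s_j$. Since $S_j=2\pi yf_j+O(y^{3\epsilon-2})$, the claim follows.

(b) For a large integer $b$, the intermediate value theorem gives $y\in(b-1,b+1)$ with
$y=b+\sum_js_jy^{-j}$. Comparing coefficients shows that
\[
  1-bT-\sum_{j=1}^ks_jT^{j+1}=(1-yT)\Bigl(1+\sum_{j=1}^kC_jT^j\Bigr),\qquad
  C_j=\sum_{i=j}^ks_iy^{j-i-1}.
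\]
The left side lies in $1+T\Z[T]$. Choosing the exponents one after another, we can write
it as $\prod_{j\le k+1}(1-T^j)^{l_j}$ modulo $T^{k+2}$, with $l_j\in\Z$.
Then~\eqref{eq:series} gives $\sum f_jT^j\equiv\log(1+\sum C_jT^j)$. Hence
$f_j=s_j/y+O(y^{-2})$ for $j\le k$, and $f_{k+1}=O(y^{-2})$. It follows that all $e_j$ are
$O(1/y)$, so $W$ is bounded, and that $S_j\to2\pi s_j$ as $b\to\infty$.
\end{proof}

\subsection*{The exponential sum}

The oscillator will turn through a large angle $Y$ between consecutive kicks. The sum we
need must therefore have the following shape.

\begin{proposition}\label{prop:K}
There are integers $m,d\ge2$ with the following property. From $n$ one can compute
polynomials $a_j\in\Q(\ii)[y]$ and $\varphi_j\in\Q[y]$ of degree at most $d$, for $|j|\le m$,
with $a_{-j}=\bar a_j$, $\varphi_{-j}=-\varphi_j$ and $\varphi_{\pm m}=0$, such that the real
function
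\begin{equation}\label{eq:K}
  K_n(y)=\sum_{j=-m}^ma_j(y)\,\e^{\ii(2\pi\varphi_j(y)+jY)},\qquad Y=y^{20d},
\end{equation}
has arbitrarily large zeros if $n$ is solvable, and tends to $+\infty$ otherwise.
\end{proposition}

\begin{proof}
\emph{Step 1: testing the equation.} Put
\[
  F(y)=y\,P_n(S(y))^2+y\,(S_1(y)-6)^2+W(y)^{g+2}-y .
\]
Suppose that $y$ is large and $F(y)\le y$. Then $W^{g+2}\le2y\le y^2$, so
Lemma~\ref{lem:code}(a) applies with $\epsilon=1/(g+2)$. It gives $s\in\Z^k$ with
\[
  S_1=2\pi s_1+o(1),\qquad
  P_n(S)=(2\pi)^gP_n(s)+O\bigl(y^{(g+1)\epsilon-1}\bigr)=(2\pi)^gP_n(s)+o(1).
\]
As $|S_1-6|$ and $|P_n(S)|$ are at most $\sqrt2$, we get $s_1=1$ and $P_n(s)=0$. So if $n$ is
not solvable, then $F(y)>y$ for all large $y$. If $n$ is solvable, apply
Lemma~\ref{lem:code}(b) to a zero of $P_n$ with $s_1=1$. It gives a sequence along which
$F(y)/y\to(2\pi-6)^2-1<0$.

\emph{Step 2: inserting the phase $Y$.} Expanding the sines, write
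\[
  F=\sum_{|j|\le m}b_j(y)\,\e^{2\pi\ii\varphi_j(y)},\qquad b_{-j}=\bar b_j,\quad
  \varphi_{-j}=-\varphi_j .
\]
By inserting zero terms we arrange that $\varphi_{\pm1}=\varphi_{\pm m}=0$. The input $n$
enters only through the coefficients of $P_n$. So $m$ can be chosen independently of $n$,
and so can an even $d\ge2$ with $\deg b_j,\deg\varphi_j\le d/2$. Put $a_0=b_0+2y^d$,
$a_{\pm1}=b_{\pm1}-y^d$, and $a_j=b_j$ otherwise. With $\eta=|\e^{\ii Y}-1|$ we get
\begin{equation}\label{eq:penalty}
  K_n=F+y^d\eta^2+O(y^{d/2}\eta).
\end{equation}
Completing the square gives $K_n\ge F-O(1)$, which settles the unsolvable case.

Let $n$ be solvable. Within distance $O(y^{1-20d})$ of every large $y$ there is a point with
$Y\in2\pi\Z$, and there $K_n=F$. Since $F'=O(y^d)$, Step~1 shows that $K_n$ is negative at
arbitrarily large points. At large points with $Y\in\pi+2\pi\Z$ we have
$K_n=4y^d+O(y^{d/2})>0$. Hence $K_n$ has arbitrarily large zeros.
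\end{proof}

\section{A kicked oscillator with a polynomial Hamiltonian}\label{sec:ham}

\subsection*{The formulas}

From now on $L=100d+1$ and $E=u^L$. In the definitions of this section, $y=1/u$ and
\begin{equation}\label{eq:scales}
  Z=y^d,\qquad w=Z^{16},\qquad Y=Z^{20},\qquad \nu=\nu(E)=\frac{Z^{100}}L,\qquad
  \sigma=\nu\,\frac{p_2}{q_2}=\nu\tan t .
\end{equation}
The Lorentzian $\ell_b(s)=b/(s^2+b^2)$, $b>0$, satisfies
\begin{equation}\label{eq:lorentz}
  \int_\R\ell_b(s)\,ds=\pi,\qquad \int_\R\ell_1(s)\,\e^{\pm\ii s}\,ds=\frac\pi\e .
\end{equation}
Since $L>d$, there are unique $c_j\in\Q[y]$ of degree at most $d$ with
\begin{equation}\label{eq:c}
  c_j-\frac yL\,c_j'=2(\varphi_{j+1}-\varphi_j),\qquad -m\le j<m .
\end{equation}
The left side is the derivative of $Ec_j$ with respect to $E$. Define
\begin{equation}\label{eq:pulses}
  \Omega=\sum_{j=-m}^{m-1}c_j(y)\,\ell_w\bigl(\sigma-(j+\tfrac12)Y\bigr),\qquad
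  A=\sum_{j=-m}^ma_j(y)\,\ell_1(\sigma-jY),
\end{equation}
and the rational function
\begin{equation}\label{eq:G}
  G=(1+\Omega)\,v-u^L+u^{150d}\,q_2\,\im(Az).
\end{equation}
The terms play the following roles.
\begin{itemize}
\item \emph{Two rotations.} Under $v-u^L$ the angle $\theta$ turns $\nu$ times faster than
$t$. Near $t=0$, the variable $\sigma$ measures the advance of $\theta$.
\item \emph{Kicks.} The last term kicks the fast oscillator near $\sigma=jY$, with
amplitude $a_j(y)$. The power of $u$ makes the resulting change of $r$ comparable to $a_j$.
\item \emph{Phase shifts.} Between two kicks, a low and wide pulse in $\Omega$ changes the
fast frequency. It adds $2\pi(\varphi_{j+1}-\varphi_j)$ to $\theta$.
\end{itemize}

\subsection*{Clearing denominators}

Each of the $4m+1$ Lorentzians in~\eqref{eq:pulses} has the form
\begin{equation}\label{eq:Delta}
  \ell_b(\sigma-cY)=\frac{b\,\nu^{-2}q_2^2}{\Delta},\qquad
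  \Delta=\bigl(p_2-cY\nu^{-1}q_2\bigr)^2+\bigl(b\,\nu^{-1}q_2\bigr)^2,
\end{equation}
with $b\in\{1,w\}$ and $c\in\frac12\Z$. Since $\nu^{-1}=Lu^{100d}$, the denominator $\Delta$
is a polynomial in $q_2,p_2$. So is the numerator, even after multiplication by $a_j(y)$ or
$c_j(y)$. Let $Q$ be the product of the denominators, and set
\begin{equation}\label{eq:Hn}
  H_n=QG+v^N,\qquad N=8m+7 .
\end{equation}
This polynomial has rational coefficients. It is even, $H_n(-x)=H_n(x)$, and $QG$
vanishes on the plane $u=0$.

For small fixed $u$, the quadratic form $\Delta$ has trace at most $2$ and determinant at
least $\nu^{-2}$. Hence $\Delta\ge\frac12u\nu^{-2}\ge E^2$, and
\begin{equation}\label{eq:Qlower}
  Q\ge E^{8m+2}.
\end{equation}

In this section and the next we consider
\[
  H=H_n+R,\qquad R\text{ real analytic},\quad R=O(|x|^{2LN+1}).
\]

\begin{lemma}\label{lem:horn}
In a punctured neighbourhood of the origin, $H>0$ where $v\ge2E$, and $H<0$ where $E\ge2v$.
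\end{lemma}

\begin{proof}
We have $\Omega=O(Z/w)$, and the last term of~\eqref{eq:G} is
$O(u^{149d+1/2}\sqrt v)=o(\sqrt{Ev})$. So $G=v-E+o(v+E)$ for $u>0$. Also
$R=o((u+v)^{LN})=o(v^N+E^N)$. If $v\ge2E$, then $QG\ge0$ and $v^N+R>0$. If $E\ge2v$, then
$QG\le-\frac13E^{8m+3}$ by~\eqref{eq:Qlower}, while $v^N+R=O(E^N)$.
\end{proof}

\begin{proposition}[Realization]\label{prop:real}
The Hamiltonian $H$ has a standard return map with parameter $\gamma K_n$, where
$\gamma=\pi^2(L-1)/(\e L^2)$.
\end{proposition}

\section{One passage through the pulses}\label{sec:passage}

This section proves Proposition~\ref{prop:real}. Let $y_0$ be large. From here on $Z$, $w$,
$Y$, $a_j$ and $\varphi_j$ stand for their values at $y_0$, so $\nu_0=Z^{100}/L$ and
$v_0\le Z^{-100}$. In contrast, $\Omega$, $A$ and $Q$ are regarded as functions of $(t,E)$,
in which all the quantities~\eqref{eq:scales} vary with $E$. Since $K_n'(y_0)=O(Z^{21})$
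and $dy_0/dr_0=O(Z^{-99})$, the parameter varies slowly, as Definition~\ref{def:std} requires.

Write
\begin{equation}\label{eq:X}
  H/Q=v(1+X)-E,\qquad X=\Omega+\Lambda+\rho ,
\end{equation}
where
\[
  \Lambda=\frac{u^{150d+1/2}}{\sqrt v}\,\cos t\;
  \frac{A\e^{\ii\theta}-\bar A\e^{-\ii\theta}}{2\ii},\qquad
  \rho=\frac{v^N+R}{Qv}.
\]
Here $\bar A$ is $A$ with conjugated coefficients, so the formulas make sense for complex
$\theta,v,E$. The angle $t$ is always real. At $v=E=v_0$ the first factor of $\Lambda$ equals
$Z^{-100}=1/(L\nu_0)$.

Replacing $t$ by $t+\pi$ preserves $\Omega$, $A$ and $Q$, changes the sign of $\Lambda$, and
replaces $R$ by another remainder of the same kind. This accounts for the factor $(-1)^j$
in (R2), and it suffices to consider $|t|\le\frac\pi2$.

\subsection*{Size of the pulses}

Put
\[
  \tau=\nu_0\tan t,\qquad
  \mu_w=\sum_{j=-m}^{m-1}\ell_w\bigl(\tau-(j+\tfrac12)Y\bigr),\qquad
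  \mu_1=\sum_{j=-m}^m\ell_1(\tau-jY),
\]
and $\tau_*=(m+1)Y$. Then $\nu_0\,dt=\cos^2t\,d\tau$, $\mu_w=O(Z^{-16})$, $\mu_1=O(1)$, and
\begin{equation}\label{eq:mass}
  \int_\R(\mu_w+\mu_1)\,d\tau=O(1),\qquad
  \int_\R(\mu_w+\mu_1)\sin^2t\,d\tau=O(Z^{-80}).
\end{equation}
For the second bound, use $\sin^2t=\tau^2/(\nu_0^2+\tau^2)$, split at $|\tau|=\tau_*$, and
note that $\mu_w+\mu_1=O(w/\tau^2)$ for $|\tau|\ge\tau_*$.

Let $\mathcal D$ be the set of $(t,\theta,v,E)$ with
\[
  |\im\theta|\le10,\qquad \operatorname{Re}v\ge\tfrac12v_0,\qquad |v|\le2v_0,\qquad
  |E/v_0-1|\le\delta:=Z^2\mu_w+Z^{-40}.
\]
Note that $\delta=O(Z^{-14})$.

\begin{lemma}\label{lem:size}
The following estimates hold uniformly on $\mathcal D$, with $A_0=A(t,v_0)$.
\begin{itemize}
\item[(a)] $\Omega=O(Z\mu_w)$, $E\Omega_E=O(Z^5\mu_w)$ and $E^2\Omega_{EE}=O(Z^9\mu_w)$.
\item[(b)] $A_0=O(Z\mu_1)$ and $A=A_0+O(Z^{-1}\mu_1)$, and likewise for $\bar A$. Moreover
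$\Lambda$, $v\Lambda_v$ and $E\Lambda_E$ are $O(Z^{-79}\mu_1)$.
\item[(c)] $\rho$, $\rho_\theta$, $v\rho_v$ and $E\rho_E$ are $O(\nu_0^{-3})$.
\end{itemize}
In particular, $X=o(\delta)$ and $vX_E=O(Z^{-11})$.
\end{lemma}

\begin{proof}
By continuity we may assume $|t|<\frac\pi2$. Consider one Lorentzian
$\ell_b(\sigma-cY)$. Its denominator has the two factors $\sigma-cY\pm\ii b$. As a function
of $E$, each is a linear combination of three powers of $E$, and its first two derivatives
with respect to $\log E$ are $O(|\tau-cY|+Y)$. At $E=v_0$ its modulus is at least
$\frac12(|\tau-cY|+b)$. The ratio of these two quantities is $O(\chi)$, where
\[
  \chi=1+\frac Y{|\tau-cY|+b}.
\]
We claim that $\chi\delta=O(Z^{-2})$. If $b=w$ or $|\tau-cY|\ge Y/4$, then $\chi=O(Z^4)$ and
the claim is clear. Otherwise $c$ is an integer and $\chi=O(Z^{20})$. In that case $\tau$ is
at distance at least $Y/4$ from the centres of all wide pulses, so
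$\mu_w=O(w/Y^2)=O(Z^{-24})$ and $\delta=O(Z^{-22})$. This proves the claim.

Consequently each Lorentzian, and each $\Delta$ in~\eqref{eq:Delta}, equals its value at
$E=v_0$ times $1+O(Z^{-2})$. Each of the first two applications of $E\partial_E$ costs a
factor $O(\chi)$, which is $O(Z^4)$ for wide pulses and $O(Z^{20})$ for narrow ones. The
polynomial coefficients in~\eqref{eq:pulses} are $O(Z)$, and so are their derivatives with
respect to $\log E$. This gives (a) and (b).

For (c), we have $1/Q=O(v_0^{-8m-2})$ by~\eqref{eq:Qlower}, and $EQ_E/Q=O(Z^{20})$. The
operators $\partial_\theta$, $v\partial_v$, $E\partial_E$ are linear vector fields in $x$, and
the complex point $x$ has norm $O(y_0^{-1/2})$. So $v^N+R$ and its images under these
operators are $O(v_0^N)$. All four quantities in (c) are therefore $O(Z^{20}v_0^4)$.
\end{proof}

\paragraph{Proof of (R1).} At a real point near the origin with $0<v/2\le E\le2v$, apply
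Lemma~\ref{lem:size} with $v_0=E$. It gives $\partial_E(H/Q)=vX_E-1<0$. Together with
Lemma~\ref{lem:horn}, this shows that for given $(t,\theta,v)$ with $v>0$ small, $H$ has
exactly one small zero $u$. At this zero $v/2<u^L<2v$ and $H_u<0$. \qed

\subsection*{Integrating the equations}

We prove (R2) and (R3) together. Take initial data at $t=-\frac\pi2$ with $|r-r_0|\le3$ and
$|\im\vartheta|\le3$. Assume that the data are real or that $K_n(y_0)=0$. We write $r(t)$ for
the current value of $\pi\nu(v)$, and keep $r$ and $\vartheta$ for the initial values. We
work on an initial interval on which
\begin{equation}\label{eq:boot}
  |v/v_0-1|\le Z^{-90},\qquad |\im\theta|\le10,
\end{equation}
and show at the end that it extends to $t=\frac\pi2$.

\medskip\noindent\emph{Step 1: the equations.} By Lemma~\ref{lem:size} and~\eqref{eq:boot},
the map $E\mapsto v(1+X)$ is a contraction of the disc $|E/v_0-1|\le\delta$ into its interior.
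Its fixed point is holomorphic in $(\theta,v)$ and equals $U^L$ for real arguments. At the
fixed point $H=0$ and $H_u\ne0$. Since $du/dE=\nu(E)$ and $E=v(1+X)$, implicit
differentiation turns~\eqref{eq:reduced} into
\[
  \frac{d\theta}{dt}=\nu(v)\,(1+X)^{1/L-1}\,\frac{1+X+vX_v}{1-vX_E},\qquad
  \frac{dr(t)}{dt}=\frac{L-1}L\,r(t)\,\nu(E)\,\frac{X_\theta}{1-vX_E}.
\]
In the first equation, the factor multiplying $\nu(v)$ is
\[
  1+\frac\Omega L+v\Omega_E+O\bigl(Z^{10}\mu_w^2+Z^{-79}\mu_1+\nu_0^{-3}\bigr).
\]
Here $Z^{10}\mu_w^2=O(Z^{-6}\mu_w)$. Evaluating $\Omega/L+v\Omega_E$ at $v=E=v_0$ changes it by
$O(Z^9\mu_w\delta)=O(Z^{-5}\mu_w)$. Put
$\omega(t)=(\Omega/L+E\Omega_E)|_{E=v_0}$, which is $O(Z^5\mu_w)$. We obtain
\begin{equation}\label{eq:dtheta}
  \frac{d\theta}{dt}=\frac{r(t)}\pi+\nu_0\,\omega(t)
  +O\bigl(Z^{-5}\nu_0(\mu_w+\mu_1)+\nu_0^{-2}\bigr).
\end{equation}
In the second equation $X_\theta=\Lambda_\theta+\rho_\theta$, and its coefficient is
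$\frac{L-1}L\pi\nu_0^2(1+O(Z^{-11}))$. By Lemma~\ref{lem:size}(b),(c),
\begin{equation}\label{eq:dr}
  \frac{dr(t)}{dt}=\frac{\pi(L-1)}{L^2}\,\nu_0\cos t\;
  \frac{A_0\e^{\ii\theta}+\bar A_0\e^{-\ii\theta}}2
  +O\bigl(Z^{-1}\nu_0\mu_1+\nu_0^{-1}\bigr).
\end{equation}
By~\eqref{eq:mass}, the error terms in~\eqref{eq:dtheta} and~\eqref{eq:dr} have integrals
$O(Z^{-5})$ and $O(Z^{-1})$ respectively.

\medskip\noindent\emph{Step 2: the phase shifts.} Let $\beta_i(t,E)$ be the ratio
$(\sigma-(i+\frac12)Y)/w$, with $\sigma$, $Y$ and $w$ varying with $E$ as
in~\eqref{eq:scales}. Define the real function
\[
  \psi(t)=\frac\partial{\partial E}\bigg|_{E=v_0}\
  \sum_{i=-m}^{m-1}E\,c_i(E^{-1/L})\Bigl(\frac\pi2+\arctan\beta_i\Bigr).
\]
Since $E\nu(E)=E^{1/L}/L$, we have
\[
  \cos^2t\;\psi'(t)=\partial_E\bigl(E\nu(E)\,\Omega\bigr)\big|_{E=v_0}=\nu_0\,\omega(t),
\]
that is, $d\psi=\omega\,d\tau$. As $\tau\to\pm\infty$ we have $\arctan\beta_i\to\pm\frac\pi2$ and
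$\partial_E\arctan\beta_i\to0$. So by~\eqref{eq:c},
\[
  \psi(-\tfrac\pi2)=0,\qquad \psi(\tfrac\pi2)=2\pi(\varphi_m-\varphi_{-m})=0 .
\]
Now let $|\tau-jY|\le Y/4$, with $|j|\le m$. Then $|\beta_i|\ge Z^4/4$ and
$E\partial_E\beta_i=O(Z^4)$, so $E\partial_E\arctan\beta_i=O(Z^{-4})$. Up to $O(Z^{-4})$, the
bracket in the definition of $\psi$ is $\pi$ for $i<j$ and $0$ for $i\ge j$.
Using~\eqref{eq:c} again,
\begin{equation}\label{eq:plateau}
  \psi(t)=2\pi\varphi_j+O(Z^{-3})\qquad\text{for }|\tau-jY|\le Y/4 .
\end{equation}
Finally $\nu_0\omega\,dt=d\psi-\omega\sin^2t\,d\tau$, and by~\eqref{eq:mass} the last term has
integral $O(Z^{-75})$. Integrating~\eqref{eq:dtheta} therefore gives
\begin{equation}\label{eq:theta}
  \theta(t)=\vartheta-\frac r2+\frac1\pi\int_{-\pi/2}^tr(t')\,dt'+\psi(t)+O(Z^{-5}).
\end{equation}

\medskip\noindent\emph{Step 3: the kicks.} By~\eqref{eq:dr}, the variation of $r(t)$ over any
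interval is $O(Z\int\mu_1\,d\tau+\nu_0^{-1})$. Thus $r(t)=r+O(Z)$ throughout, and $r(t)$ varies
by only $O(Z^{-19})$ on each of the ranges $\tau\le-\tau_*$ and $\tau\ge\tau_*$. On the middle
range $|\tau|\le\tau_*$ we have $t=O(Z^{-80})$ and $\nu_0t=\tau+O(Z^{-140})$. On that range,
therefore,
\[
  \frac1\pi\int_{-\pi/2}^tr(t')\,dt'=\frac r2+\frac{rt}\pi+O(Z^{-19})=\frac r2+\tau+O(Z^{-19}).
\]
With~\eqref{eq:plateau} and~\eqref{eq:theta} this gives
\[
  \theta(t)=\vartheta+\tau+2\pi\varphi_j+O(Z^{-3})\qquad\text{for }|\tau-jY|\le Y/4 .
\]
In this window $\cos t=1+O(Z^{-160})$, and the mass of $\ell_1(\tau-jY)$ outside it is
$O(Z^{-20})$. Hence, once $\tau\ge\tau_*$, \eqref{eq:lorentz} yields
\begin{align*}
  \int_{-\pi/2}^t\nu_0\cos t'\,A_0\,\e^{\ii\theta}\,dt'
  &=\sum_{j}a_j\Bigl(\int_\R\ell_1(s-jY)\,\e^{\ii(\vartheta+s+2\pi\varphi_j)}\,ds+O(Z^{-3})\Bigr)\\
  &=\frac\pi\e\,K_n(y_0)\,\e^{\ii\vartheta}+O(Z^{-2}).
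\end{align*}
Since $K_n$ is real, the term with $\bar A_0$ gives the same expression with
$\e^{-\ii\vartheta}$. By~\eqref{eq:dr},
\begin{equation}\label{eq:rout}
  r(t)=r+\gamma K_n(y_0)\cos\vartheta+O(Z^{-1})\qquad\text{for }\tau\ge\tau_* .
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.} From $r(t)=r_0+O(Z)$ we get
$v/v_0-1=O(Z^{-99})$. If the data are real, then $\theta$ is real. If $K_n(y_0)=0$, then
$r(t)=r+O(Z^{-1})$ outside the middle range, and~\eqref{eq:theta} gives
$|\im\theta|\le3+\frac32+3+o(1)$. In both cases the inequalities~\eqref{eq:boot} hold with room
to spare. So the solution exists and satisfies them up to $t=\frac\pi2$.

Now~\eqref{eq:rout} is the first formula in (R2). It also shows that
$\frac1\pi\int_{-\pi/2}^{\pi/2}r(t)\,dt=\frac12(r+r')+O(Z^{-1})$. By~\eqref{eq:theta} and
$\psi(\frac\pi2)=0$,
\[
  \vartheta'=\theta(\tfrac\pi2)+\tfrac12r'=\vartheta+r'+O(Z^{-1}),
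\]
which is the second formula. The remaining assertions of (R3) follow from Step~1
and~\eqref{eq:boot}. Proposition~\ref{prop:real} is proved. \qed

\section{Proof of the Main Theorem}\label{sec:proof}

The integers $m$, $d$, $L$ and $N$ do not depend on $n$. So there is $D\ge2LN$ that bounds the
degrees of all $H_n$. The coefficients of $H_n$ are obtained from $n$ by rational
arithmetic. Since $H_n$ is even and vanishes at the origin, $dH_n(0)=0$.

Let $H=H_n+R$, with $R$ real analytic and $R=O(|x|^{D+1})$. By Proposition~\ref{prop:real},
$H$ has a standard return map with parameter $\gamma K_n$, and $\gamma>0$. If $n$ is solvable,
then $H$ is stable by Propositions~\ref{prop:K} and~\ref{prop:stable}. If not, then $H$ is
unstable by Propositions~\ref{prop:K} and~\ref{prop:unstable}. This
proves~\eqref{eq:reduction} and shows that $H_n$ is $D$-determined.

A polynomial has finitely many critical values, so the critical points of $H_n$ near the
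origin lie in $\{H_n=0\}$. By (R1) the origin is the only one. Thus every $H_n$ satisfies the
promise in the theorem. A stability test valid under that promise would decide which $n$ are
solvable, contrary to Fact~\ref{fact:dprm}. \qed

\paragraph{Summary of the construction.} The polynomial $H_n$ is computed as follows.
\begin{enumerate}
\item Homogenize $P(n,\cdot)$ and form the function $F$ in the proof of
Proposition~\ref{prop:K}.
\item Expand $F$ in exponentials and add the penalty, to obtain the $a_j$ and $\varphi_j$.
\item Solve~\eqref{eq:c}, and form $\Omega$, $A$ and $G$ by~\eqref{eq:pulses}
and~\eqref{eq:G}.
\item Multiply by $Q$ and add $v^N$.
\end{enumerate}

\section{One and three degrees of freedom}\label{sec:other}

The following elementary criterion shows that the Main Theorem is sharp. We include the
proof for completeness.

\begin{proposition}\label{prop:one}
A polynomial $H$ on $\R^2$ with $H(0)=0$ and $dH(0)=0$ is stable if and only if $H\equiv0$ or the
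origin is an isolated zero of $H$. For rational coefficients this is decidable.
\end{proposition}

\begin{proof}
If the origin is an isolated zero, then $H$ or $-H$ is a Lyapunov function. Suppose that it
is not isolated and that $H\not\equiv0$. Choose a closed disc $B$ about the origin in which
all critical points are zeros of $H$. By the local conic structure of algebraic
sets~\cite[\S9.3]{BCR}, we may also assume that $\{H=0\}\cap B$ is connected and meets
$\partial B$. If a forward orbit of nonzero energy stayed in $B$, the Poincar\'e--Bendixson
theorem would give a periodic orbit in $B$ with that energy. It would surround an
equilibrium, hence a zero of $H$, and so it would meet $\{H=0\}$. This is absurd. As points
with $H\neq0$ are dense, $H$ is unstable. The criterion is a first-order sentence over the
real field, so Tarski's algorithm decides it.
\end{proof}

To make the equilibrium nondegenerate we pass to a rotating frame. This is a symplectic
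counterpart of the device that Korda uses to remove nonzero equilibria~\cite[\S7]{Kor}. On
$\R^6$ put $\zeta_j=p_j+\ii q_j$ and
\[
  J=\tfrac12\bigl(|\zeta_3|^2-|\zeta_1|^2-|\zeta_2|^2\bigr).
\]

\begin{theorem}\label{thm:elliptic}
For some integer $D'$, stability is undecidable for polynomial Hamiltonians on $\R^6$ with
rational coefficients and degree at most $D'$ that have the form $J+O(|\zeta|^4)$.
\end{theorem}

\begin{proof}
\emph{Construction.} Fix $h$ with $2h\ge D$. Since $H_n$ is even, it is a sum of homogeneous
parts $H_{n,2j}$ of degrees $2j$, with $1\le j\le h$. Regard them as real functions of
$(\zeta_1,\zeta_2)$, and set
\[
  \widehat H_n=J+\sum_{j=1}^h|\zeta_3|^{2h-2j}\,H_{n,2j}(\zeta_3\zeta_1,\,\zeta_3\zeta_2).
\]
This polynomial has the required form and degree at most $4h$. It is invariant under the
flow of $J$, so both $\lambda_1=\widehat H_n-J$ and $\lambda_2=2J$ are conserved.

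\emph{Reduction.} Write $\zeta_j=\sqrt{2I_j}\,\e^{\ii\theta_j}$. The identity
\[
  \sum_jI_j\,d\theta_j=I_1\,d(\theta_1+\theta_3)+I_2\,d(\theta_2+\theta_3)+J\,d\theta_3
\]
shows that $x=\e^{\ii\theta_3}(\zeta_1,\zeta_2)\in\R^4$ and $(\theta_3,J)$ are canonical
coordinates on $\{\zeta_3\ne0\}$. In them $|\zeta_3|^2=\lambda_2+|x|^2$, and $x$ moves according
to the Hamiltonian $(\lambda_2+|x|^2)^hH_n(x)$, at energy $\lambda_1$. Up to a positive change of
time, it therefore follows an orbit of $H_n^\lambda$ in $\{H_n^\lambda=0\}$, in the notation of
Section~\ref{sec:return}.

\emph{The unsolvable case.} The orbits of Proposition~\ref{prop:unstable} lift to orbits of
$\widehat H_n$ with $\lambda=0$ and $|\zeta|=\sqrt2\,|x|$. So $\widehat H_n$ is unstable.

\emph{The solvable case.} Let $y_0$ be a large zero of $K_n$. The box, its lid and its shell
are defined by conditions on $v=|\zeta_1|^2$ and $u=|\zeta_2|^2$, which make sense on all of
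$\R^6$. An orbit starting close to the origin has small $\lambda$. On the lid and in the shell
$u+v\ge v_0/2$, so $\zeta_3\ne0$ there and the reduction is valid. By Lemma~\ref{lem:barrier},
$(\zeta_1,\zeta_2)$ never leaves the box. Then $|\zeta_3|^2=\lambda_2+u+v$ stays small as well.
Since $y_0$ can be arbitrarily large, $\widehat H_n$ is stable. Fact~\ref{fact:dprm} completes
the proof.
\end{proof}

\end{document}
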